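\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cI}{{\cal I}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\pf}{\noindent{\em Proof. }}
\newcommand{\eop}{\hfill$\square$\medskip}
\begin{document}

\title{The Zakharov-Shabat problem on the semi-line at finite energy:
complete spectral characterization and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The spectral transform of the focusing Zakharov-Shabat system on $x>0$ is
characterized for all square integrable potentials. A function $\rho$,
meromorphic in the upper half-plane, is such a transform if and only if it
vanishes at $i\infty$ and its spherical derivative is square integrable with
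the weight $\im k$. This weighted integral is $\pi/4$ times the energy of the
potential. Infinitely many poles, multiple poles and singularities on the real
axis are all allowed, and the potential is recovered from a Hilbert problem
which is proved to be uniquely solvable. The class is invariant under
stimulated Raman scattering and sine-Gordon (light cone). The fields at
$x\to\infty$ are then determined. On a sharp line they switch from the unstable
to the stable state at one critical time, which is computed from the data.
\end{abstract}

\section{Introduction}

The inverse spectral transform for the Zakharov-Shabat system \cite{zs,akns} is
a nonlinear version of the Fourier transform. To use it for a boundary value
problem on the semi-line one needs a class of potentials which the evolution
preserves, and a description of the corresponding spectral data.

Leon and Spire \cite{ls} wrote the inverse problem on $x>0$ as a Hilbert problem
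and applied it to stimulated Raman scattering (SRS) and to sine-Gordon. Their
conditions on the reflection coefficient $\rho(k)$ are sufficient ones: finitely
many simple poles, continuity on the real axis, and an expansion in $1/k$.
Unique solvability of the integral equations is assumed. These conditions do not
survive the evolution. In the explicit example of \cite{ls}, a constant boundary
value makes $\rho$ discontinuous at $k=0$, and it can create infinitely many
poles, which may be real. Integrability of the potential is also lost in
general, as Li and Miller \cite{lm} proved for the sharp-line Maxwell-Bloch
system. The energy $\int_0^\infty|q|^2dx$, on the other hand, stays finite.

The spectral data of potentials which are at least integrable are studied in
\cite{ds,bk}. Zhou \cite{zhou} showed that arbitrary spectral singularities can
be bypassed by a change of contour. Sakhnovich's theory of generalized Weyl
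functions, reviewed in \cite{sakh}, recovers a locally bounded potential from any
function which is holomorphic in some half-plane $\im k>M$ and equal there to
${\rm const}/k+{\cal O}(1/k^2)$. It also gives the time evolution and solves the
Goursat problem for sine-Gordon. This theory is local in $x$, and does not tell
which functions come from potentials of finite energy. The recent Riemann-Hilbert
treatment of sine-Gordon in \cite{karp} uses weighted Sobolev spaces, and there
the decay at infinity is a requirement on the solution.

The finite energy problem has been solved in two neighboring cases. One is the
defocusing case \cite{sw,den}, where the operator is self-adjoint and $\rho$ has
no poles. The other is the discrete $SU(2)$ transform, whose range on the
half-line was found by Tsai \cite{tsai}; see also \cite{amt,abot}. For the
continuous focusing system the trace formula is known at the $L^2$ level
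\cite{kt}, but we know of no description of the range.

We prove here that $q\mapsto\rho$ is a bijection from $L^2(0,\infty)$ onto the
set of meromorphic functions in $\im k>0$ which vanish at $i\infty$ and make the
right-hand side of
\begin{equation}\label{main}
\int_0^\infty|q|^2dx=\frac4\pi\iint_{\im k>0}
\frac{|\rho'(k)|^2}{(1+|\rho(k)|^2)^2}\ \im k\ d^2k
\end{equation}
finite, and that \eqref{main} holds. In the linear limit this is the Paley-Wiener
theorem together with the Littlewood-Paley identity. Solitons and radiation are
counted by the same integral.

The theorem also allows us to find the fields at $x\to\infty$. For sharp-line SRS
in a medium initially at rest, the long distance behavior is studied in
\cite{men,ms,fm}. Li and Miller \cite{lm} proved that an unstable Maxwell-Bloch
medium decays under a generic Schwartz pulse without eigenvalues or spectral
singularities. Broadened lines are treated in \cite{bpz}. We allow any initial
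datum of finite energy and any finite positive measure as line shape. One
consequence is a necessary and sufficient condition for the decay of the unstable
medium.

Two limitations should be stated. We work in the reduction $r=-\bar q$, which
covers both applications of \cite{ls}, and do not treat two independent
potentials. Our limits at $x\to\infty$ hold in the mean and without a rate,
whereas \cite{lm} gives pointwise asymptotics for its smaller class.

The direct and inverse problems occupy sections \ref{sec:dir} and \ref{sec:hilb},
where the main theorem is stated as a list of properties P.1 to P.7. Section
\ref{sec:srs} treats SRS and Maxwell-Bloch. Section \ref{sec:sg} treats
sine-Gordon and ends with the example left out of the theory of \cite{ls}.

\section{The direct problem\label{sec:dir}}

\subsection{Basic solutions}

We write $k=\xi+i\eta$ and $\C_+=\{\eta>0\}$. The symbol $|\cdot|$ is the
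Euclidean or operator norm, $\|\cdot\|$ is the norm of $L^2(0,\infty)$, and
$e_1,e_2$ is the standard basis of $\C^2$. We put
$f^*(k)=\overline{f(\bar k)}$, entry by entry. Standard facts on Hardy spaces
and canonical factorization are taken from \cite{garnett}.

For $q\in L^2_{\rm loc}[0,\infty)$ let $Y(k,x)$ solve
\begin{equation}\label{zs}
Y_x=(-ik\sigma_3+Q)Y\ ,\quad Y(k,0)={\bf 1}\ ,\quad
Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix} .
\end{equation}
The matrix $Y$ is entire in $k$ and has determinant 1. Since $Q$ is
anti-Hermitian, $Y$ is unitary for real $k$, and
\begin{equation}\label{Ybound}
|Y^{\pm1}|\le e^{|\eta|x}\ ,\qquad Y=JY^*J^{-1}\ ,\quad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix} .
\end{equation}
The vectors $F=(\beta,\alpha)^T=e^{-ikx}Yv$, $v\in\C^2$, are the solutions of
\begin{equation}\label{ab}
\beta_x=-2ik\beta+q\alpha\ ,\qquad \alpha_x=-\bar q\beta\ ,
\end{equation}
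and each of them satisfies
\begin{equation}\label{mono}
\partial_x|F|^2=4\eta|\beta|^2\ .
\end{equation}

\subsection{Boundary behaviors}

\begin{lemma}\label{l:jost}
Let $q\in L^2(0,\infty)$ and $k\in\C_+$. System \eqref{ab} has a solution
$F(k,x)$, holomorphic in $k$, which tends to $e_2$ as $x\to\infty$. Every bounded
solution is a multiple of it, and
\begin{equation}\label{jost}
0<|F|\le1\ ,\quad \|\beta(k,\cdot)\|\le\frac{\|q\|}{2\eta}\ ,\quad
|\alpha-1|\le\frac{\|q\|^2}{2\eta}\ .
\end{equation}
\end{lemma}
\pf Consider
\begin{equation}\label{volt}
\beta(x)=-\int_x^\infty q(s)\alpha(s)e^{2ik(s-x)}ds\ ,\quad
\alpha(x)=1+\int_x^\infty\bar q\beta\ ds\ .
\end{equation}
With all norms taken on $(X,\infty)$, the first formula gives
$\|\beta\|_2\le\|q\|_2\|\alpha\|_\infty/2\eta$ and
$\|\beta\|_\infty\le\|q\|_2\|\alpha\|_\infty/2\sqrt\eta$. So \eqref{volt} is a
contraction for $\alpha\in L^\infty(X,\infty)$ once
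$\int_X^\infty|q|^2<2\eta$. Its solution is holomorphic in $k$, tends to $e_2$,
and extends to $x\ge0$ by \eqref{ab}. From \eqref{mono} we get $|F|\le1$, and then
\eqref{volt} gives \eqref{jost}. The determinant of two solutions is a constant
times $e^{-2ikx}$, so it vanishes if both are bounded.\eop

We call $F$ the {\em Jost vector}. The {\em spectral transform} of $q$ and the
transmission coefficient are
\begin{equation}
\rho(k)=\frac{\beta(k,0)}{\alpha(k,0)}\ ,\qquad\tau(k)=\frac1{\alpha(k,0)}\ .
\end{equation}
They are meromorphic in $\C_+$. In the notation of \cite{ls} they are $\rho^+$ and
$\tau^+$, and $\tau F=\phi_2^+$. By \eqref{jost}, $\rho(i\eta)\to0$ as
$\eta\to\infty$.

\subsection{Large $k$ behaviors}

\begin{lemma}\label{l:mass}
Let $q\in L^2_{\rm loc}[0,\infty)$. Suppose that for each $k=i\eta$, $\eta>0$,
system \eqref{ab} has a solution with $|F|\le1$ on $x\ge0$, and that
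$\alpha(i\eta,0)\to1$ as $\eta\to\infty$. Then
\begin{equation}\label{lsc}
\|q\|^2\le\liminf_{\eta\to\infty}\ \eta\,(1-|F(i\eta,0)|^2)\ .
\end{equation}
For the Jost vector of $q\in L^2(0,\infty)$,
\begin{equation}\label{mass}
\|q\|^2=\lim_{\eta\to\infty}\eta\,(1-|F(i\eta,0)|^2)
=\lim_{\eta\to\infty}2\eta\,(1-\alpha(i\eta,0))\ .
\end{equation}
\end{lemma}
\pf Integration of \eqref{mono} gives
$\|2\eta\beta\|^2\le\eta(1-|F(i\eta,0)|^2)$, with equality for the Jost vector.
Take a sequence $\eta\to\infty$ along which the right-hand side has a finite
limit. Then $\|\beta\|\to0$, and so
$\alpha(x)=\alpha(0)-\int_0^x\bar q\beta\to1$ locally uniformly. Hence
$2\eta\beta=\beta_x-q\alpha\to-q$ in the sense of distributions. Being bounded in
$L^2$, the sequence converges weakly, which proves \eqref{lsc}. For the Jost
vector we also have $\|2\eta\beta\|\le\|q\|$, whence the first limit in
\eqref{mass}. The second follows from \eqref{volt} and the weak convergence.\eop

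The second limit is well known, see e.g. \cite{amt}. What we shall need is that
\eqref{lsc} requires no decay of $q$.

\subsection{Analytical properties}

For $\rho$ meromorphic in $\C_+$ let $\rho^\#=|\rho'|/(1+|\rho|^2)$. Its square is
smooth, also at the poles. With $y=\im z$, define
\begin{equation}
E(\rho)=\frac4\pi\iint_{\C_+}y\,\rho^\#(z)^2\,d^2z\ ,\qquad
u_\rho(k)=\frac2\pi\iint_{\C_+}\Gamma(k,z)\,\rho^\#(z)^2\,d^2z\ ,
\end{equation}
where $\Gamma$ is the Green function
\begin{equation}
\Gamma(k,z)=\log\left|\frac{k-\bar z}{k-z}\right|
=\frac12\log\Big(1+\frac{4\eta y}{|k-z|^2}\Big)\ .
\end{equation}
Thus $u_\rho$ is, up to a constant factor, the Ahlfors-Shimizu characteristic of
$\rho$ with base point $k$. The class of spectral data will be
\begin{equation}
\cR=\{\rho\ \hbox{meromorphic in}\ \C_+\ :\
E(\rho)<\infty\ ,\ \lim_{\eta\to\infty}\rho(i\eta)=0\}\ .
\end{equation}

For fixed $\eta$ and $z$, the function $\Gamma$ decreases with $|\xi-\re z|$, and
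\begin{equation}\label{green}
\max_\xi\Gamma=\log\left|\frac{\eta+y}{\eta-y}\right|\ ,\qquad
\int_\R\Gamma\,d\xi=2\pi\min(\eta,y)\ .
\end{equation}
The function $\log|(s+1)/(s-1)|$ is locally integrable and ${\cal O}(1/s)$ at
infinity. Therefore, with an absolute constant $C$,
\begin{equation}\label{Lambda}
\Lambda(\delta,y):=\int_\delta^{2\delta}\log\left|\frac{\eta+y}{\eta-y}\right|
d\eta\le Cy\ ,\qquad\lim_{\delta\to0}\Lambda(\delta,y)=0\ .
\end{equation}

\begin{lemma}\label{l:green}
Let $\rho$ be meromorphic in $\C_+$. Then
$\liminf_{\eta\to\infty}\eta\,u_\rho(i\eta)=E(\rho)$. If
$F=(\beta,\alpha)^T\not\equiv0$ is holomorphic in $\C_+$, with $|F|\le1$ and
$\beta=\rho\alpha$, then $|F|^2\le e^{-u_\rho}$.
\end{lemma}
\pf Since $\eta\Gamma(i\eta,z)\to2y$, Fatou's lemma shows that the lower limit is
at least $E(\rho)$. If $E(\rho)<\infty$, then \eqref{green}, \eqref{Lambda} and
dominated convergence give
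$\int_\delta^{2\delta}u_\rho(i\eta)d\eta\to E(\rho)\log2$ as $\delta\to\infty$. So
the lower limit is at most $E(\rho)$.

The function $-\log|F|^2$ is nonnegative and superharmonic. Away from the zeros of
$F$,
\begin{equation}\label{lapl}
\Delta\log|F|^2=4|\beta'\alpha-\beta\alpha'|^2/|F|^4=4(\rho^\#)^2\ .
\end{equation}
By the Riesz decomposition theorem, $-\log|F|^2$ is at least the Green potential
of its Riesz measure, hence at least $u_\rho$.\eop

Apply this to $F(k,0)$ and use \eqref{mass}. We obtain
\begin{equation}\label{half}
q\in L^2(0,\infty)\quad\Rightarrow\quad\rho\in\cR\ ,\quad E(\rho)\le\|q\|^2\ .
\end{equation}
The next lemma builds, from $\rho$ alone, the candidate for the Jost vector.

\begin{lemma}\label{l:lift}
Let $\rho\in\cR$ and $E=E(\rho)$. There is a vector $F_\rho=(\beta,\alpha)^T$,
holomorphic in $\C_+$, such that
\begin{equation}\label{lift}
\beta=\rho\alpha\ ,\quad|F_\rho|^2=e^{-u_\rho}\ ,\quad|1-\alpha|\le E/2\eta\ ,
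\end{equation}
and $|F_\rho|=1$ a.e. on $\R$. For each $\gamma>E/4$, $\rho$ belongs to
$H^2\cap H^\infty$ of the half-plane $\eta>\gamma$.
\end{lemma}
\pf The potential $u_\rho$ is finite and continuous, and
$\Delta u_\rho=-4(\rho^\#)^2$. By Weierstrass' theorem $\rho$ is the ratio of the
components of a holomorphic vector $F_0$ without zeros. By \eqref{lapl},
$\log|F_0|^2+u_\rho=2\re H$ with $H$ holomorphic. Put $F_\rho=e^{-H}F_0$. By
\eqref{green}, $\int u_\rho(\xi+i\eta)d\xi\to0$ as $\eta\to0$, so Fatou's lemma
gives $|F_\rho|=1$ a.e. on $\R$.

We now follow the proof of Julia's lemma. Because $|F_\rho|\le1$, the Pick kernel
$i(1-\langle F_\rho(k),F_\rho(z)\rangle)/(k-\bar z)$ is positive semidefinite.
Thus
$$\frac{|1-\langle F_\rho(k),F_\rho(z)\rangle|^2}{|k-\bar z|^2}\le
\frac{1-|F_\rho(k)|^2}{2\eta}\ \frac{1-|F_\rho(z)|^2}{2y}\ .$$
By Lemma \ref{l:green} there is a sequence $z=iy\to i\infty$ with
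$yu_\rho(iy)\to E$. Since $\rho(iy)\to0$, a subsequence of $F_\rho(iy)$ tends to a
unimodular multiple of $e_2$. We choose the free imaginary constant in $H$ so that
this limit is $e_2$. In the limit the inequality becomes
\begin{equation}
4\eta\,|1-\alpha|^2\le E\,(1-|F_\rho|^2)\le E\,(1-|\alpha|^2)\ .
\end{equation}
It implies $|1-\alpha|\le E/2\eta$ and $|\alpha|\ge(4\eta-E)/(4\eta+E)$.

The harmonic function $\re(1-\alpha)$ lies between $0$ and $E/2\eta$, so it is the
Poisson integral of a measure of mass at most $\pi E/2$. As
$|\beta|^2\le1-|\alpha|^2\le2\re(1-\alpha)$, we get
$\int|\beta(\xi+i\eta)|^2d\xi\le\pi E$. Together with the lower bound on
$|\alpha|$ this proves the last assertion.\eop

\section{Solution of the Hilbert problem\label{sec:hilb}}

\subsection{Statement of the problem}

Given $\rho\in\cR$, fix $\gamma>E(\rho)/4$ and let $C_\pm$ be the lines
$\R\pm i\gamma$, oriented from left to right. On these lines we write the Cauchy
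system of \cite{ls},
\begin{align}
\psi_1(k,x)&=e_1+\frac1{2i\pi}\int_{C_-}\frac{d\lambda}{\lambda-k}\,
\rho^*(\lambda)e^{2i\lambda x}\psi_2(\lambda,x)\ ,\quad\eta>-\gamma\ ,
\label{c1}\\
\psi_2(k,x)&=e_2+\frac1{2i\pi}\int_{C_+}\frac{d\lambda}{\lambda-k}\,
\rho(\lambda)e^{-2i\lambda x}\psi_1(\lambda,x)\ ,\quad\eta<\gamma\ .
\label{c2}
\end{align}
With $\psi_{ij}$ the entries of the matrix $\Psi=(\psi_1,\psi_2)$, we set
\begin{align}
q(x)&=h(x)-\frac1\pi\int_{C_+}\rho(\lambda)e^{-2i\lambda x}
(\psi_{11}(\lambda,x)-1)\,d\lambda\ ,\label{q}\\
h(x)&=-\frac1\pi\int_{C_+}\rho(\lambda)e^{-2i\lambda x}d\lambda\ .\notag
\end{align}
The last integral is $e^{2\gamma x}$ times a Fourier transform in the $L^2$ sense.

\begin{theorem}\label{t:main}
The spectral transform is a bijection from $L^2(0,\infty)$ onto $\cR$, and
$\|q\|^2=E(\rho)$. More precisely, the following properties hold.
\end{theorem}

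{\bf P.1 :} For every $\rho\in\cR$ and $x\ge0$, the system \eqref{c1}\eqref{c2} has
exactly one solution with $\psi_1-e_1\in L^2(C_+)$ and $\psi_2-e_2\in L^2(C_-)$.

{\bf P.2 :} Formula \eqref{q} defines $q\in L^2_{\rm loc}[0,\infty)$, and
$\Psi=Ye^{ik\sigma_3x}$, where $Y$ solves \eqref{zs} for this $q$.

{\bf P.3 :} For each $x\ge0$ the vector $\phi_2=\psi_2+\rho e^{-2ikx}\psi_1$ is
bounded in the half-plane $\eta\ge\gamma+1$.

{\bf P.4 :} $\|q\|^2=E(\rho)$. The spectral transform of $q$ is $\rho$, and its Jost
vector at $x=0$ is $F_\rho$.

{\bf P.5 :} No other potential in $L^2(0,\infty)$ has the transform $\rho$.

{\bf P.6 :} $\|q_j-q\|\to0$ if and only if $E(\rho_j)\to E(\rho)$ and
$\rho_j(i\eta)\to\rho(i\eta)$ for all large $\eta$.

{\bf P.7 :} $\cR$ is also the set of ratios $\beta/\alpha$ of bounded holomorphic
functions in $\C_+$ such that $|\alpha|^2+|\beta|^2=1$ a.e. on $\R$ and
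\begin{equation}\label{fact}
\alpha(k)=\prod_n\frac{k-k_n}{k-\bar k_n}\
\exp\Big(\frac i2\int_\R\frac{d\mu(\lambda)}{\lambda-k}\Big)\ ,
\end{equation}
where $k_n\in\C_+$, $\sum\im k_n<\infty$, and $\mu$ is a finite positive measure.
Such a pair is the Jost vector at $x=0$ exactly when $\alpha$ and $\beta$ have no
common inner factor. In that case the $k_n$ are the poles of $\rho$ and, with
$\mu_s$ the singular part of $\mu$,
\begin{equation}\label{trace}
\|q\|^2=\frac1\pi\int_\R\log(1+|\rho|^2)\,d\lambda+4\sum_n\im k_n+\mu_s(\R)\ .
\end{equation}

Property P.7 is the continuous counterpart of Tsai's theorem \cite{tsai}. Proving
an identity through two opposite inequalities, as we do for P.4, is the usual
method for sum rules in the self-adjoint theory \cite{ks}.

\subsection{The solution}

\paragraph*{Property P.1 :}
For real $\xi$ put $f_1=\psi_1(\xi+i\gamma,x)-e_1$,
$f_2=\psi_2(\xi-i\gamma,x)-e_2$ and
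$$R_x(\xi)=\rho(\xi+i\gamma)e^{-2i(\xi+i\gamma)x}\ .$$
By Lemma \ref{l:lift}, $R=R_x\in L^2\cap L^\infty$. The system reads
\begin{equation}\label{op}
f_1=S_+\bar R\,(e_2+f_2)\ ,\quad f_2=-S_-R\,(e_1+f_1)\ ,
\end{equation}
where
$$S_\pm f(\xi)=\pm\frac1{2i\pi}\int_\R\frac{f(s)\,ds}{s-\xi\mp2i\gamma}\ .$$
The operator $S_\pm$ multiplies the mode $e^{ip\xi}$ by $e^{-2\gamma|p|}$ if
$\pm p>0$, and by $0$ otherwise. So $0\le S_\pm\le1$. Eliminating $f_2$, we have to
invert $1+S_+T$ with $T=\bar RS_-R\ge0$. The inverse is
$$1-S_+^{1/2}\big(1+S_+^{1/2}TS_+^{1/2}\big)^{-1}S_+^{1/2}T\ .$$
This proves P.1. The positivity used here is a form of the usual vanishing lemma
for Schwarz symmetric Hilbert problems.

The argument works for any $R\in L^2\cap L^\infty$. The operators $S_+\bar R$ and
$S_-R$ have Hilbert-Schmidt norm $\|R\|_2/\sqrt{8\pi\gamma}$. Hence $(f_1,f_2)$
depends continuously on such $R$ in the $L^2$ norm.

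\paragraph*{Property P.2 :}
First replace $\rho$ on $C_+$ by its restriction to $|\xi|\le j$, and $\rho^*$
accordingly. Then $R_x$, and with it $\Psi$, is continuously differentiable in $x$,
and the dressing argument of \cite{ls} applies. Let
$$D_1=\partial_x\psi_1+ik(\sigma_3-1)\psi_1\ ,\quad
D_2=\partial_x\psi_2+ik(\sigma_3+1)\psi_2\ .$$
Differentiate \eqref{c1}\eqref{c2} and use
$$\mp2i\lambda+ik(\sigma_3\pm1)=i\lambda(\sigma_3\mp1)+i(k-\lambda)(\sigma_3\pm1)\ .$$
We find that $(D_1,D_2)$ solves the same system with the free terms $e_1,e_2$
replaced by $re_2,qe_1$, where
$$q=-\frac1\pi\int_{C_+}\rho e^{-2i\lambda x}\psi_{11}\,d\lambda\ ,\quad
r=\frac1\pi\int_{C_-}\rho^*e^{2i\lambda x}\psi_{22}\,d\lambda\ .$$
The pair $(-J\psi_2^*,J\psi_1^*)$ solves \eqref{c1}\eqref{c2}, so by uniqueness
$\psi_2=J\psi_1^*$, and $r=-\bar q$. The new free terms are therefore $Qe_1,Qe_2$,
and the differences $D_i-Q\psi_i$ solve the homogeneous system. They are in $L^2$,
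being Cauchy integrals of compactly supported $L^2$ densities on the other line.
Hence $D_i=Q\psi_i$.

Now let $j\to\infty$, with $x$ in a bounded interval $[0,L]$. The truncations of
$R_x$ converge in $L^2$ uniformly in $x$, and together with their limits they form
a compact set. So $f_1,f_2$ converge in $L^2$ uniformly in $x$. It follows that
$\psi_1,\psi_2$ converge uniformly in $x$ for fixed $k$, and that the potentials
converge in $L^2(0,L)$ to \eqref{q}. The equations $D_i=Q\psi_i$ pass to the limit
in integrated form.

At $x=0$ the pair $(e_1,e_2)$ solves \eqref{c1}\eqref{c2}, by Cauchy's theorem for
$H^2$. So $\Psi(k,0)={\bf 1}$, and P.2 is proved. In particular $\psi_1$ and
$\psi_2$ extend to entire functions of $k$.

Note that $q-h$ is continuous and vanishes at $x=0$. When
$\rho=q_0/2ik+{\cal O}(1/k^2)$ this gives the boundary value $q(0^+)=q_0$ of
\cite{ls}.

\paragraph*{Property P.3 :}
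Consider the right-hand side of \eqref{c2} for $\eta>\gamma$. Its density is
holomorphic near $C_+$, so by the Plemelj formula its boundary value on $C_+$ is
$\psi_2+\rho e^{-2ikx}\psi_1$. It therefore equals $\phi_2$ throughout
$\eta>\gamma$. The density is in $L^2(C_+)$, and the Cauchy-Schwarz inequality gives
the bound.

\paragraph*{Property P.4 :}
This is the step where the behavior of $\rho$ near the real axis produces the decay
of $q$. Put
$$\tilde F(k,x)=e^{-ikx}Y(k,x)F_\rho(k)\ .$$
This vector solves \eqref{ab} and is holomorphic in $\C_+$. For $\eta>\gamma$ it is
$\phi_2$ times the second component of $F_\rho$, so for fixed $x$ it is bounded in
$\eta\ge\gamma+1$. Moreover $|\tilde F|\le e^{2\eta x}$ by \eqref{Ybound}. Thus
$\tilde F$ is bounded in $\C_+$, with upper limit at most 1 on the real axis. The
Phragm\'en-Lindel\"of principle gives a bound independent of $x$:
\begin{equation}
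|\tilde F(k,x)|\le1\ ,\quad k\in\C_+\ ,\ x\ge0\ .
\end{equation}
Lemmas \ref{l:mass}, \ref{l:green} and \ref{l:lift} now yield
\begin{equation}
\|q\|^2\le\liminf_{\eta\to\infty}\eta\,(1-e^{-u_\rho(i\eta)})\le E(\rho)\ .
\end{equation}
So $q$ has a Jost vector $F$. By Lemma \ref{l:jost}, $\tilde F=\chi(k)F$ with $\chi$
holomorphic and free of zeros. Hence the transform of $q$ is $\rho$, and
\eqref{half} gives $\|q\|^2=E(\rho)$. Letting $x\to\infty$ we get $|\chi|\le1$, while
Lemma \ref{l:green} gives $|F(k,0)|\le|F_\rho(k)|$, that is $|\chi|\ge1$. So $\chi$
is constant, and the limit $k\to i\infty$ shows that $\chi=1$.

\paragraph*{Property P.5 :}
We use the classical Liouville argument. Let $q$ and $\hat q$ have the same
transform, and put $M=Y\hat Y^{-1}$. For large $\eta$ the matrix
$$\Xi=Y\begin{pmatrix}1&\rho\\0&1\end{pmatrix}e^{ik\sigma_3x}
=(e^{ikx}Ye_1\ ,\ \tau F)$$
has determinant 1 and is bounded, by \eqref{Ybound} and \eqref{jost}. The same holds
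for $\hat\Xi$, and $M=\Xi\,\hat\Xi^{-1}$. By \eqref{Ybound}, $M$ is then also bounded
in the reflected half-plane and in the remaining strip. So $M$ does not depend on
$k$. In the equation $M_x=-ik[\sigma_3,M]+QM-M\hat Q$ the coefficient of $k$ must
vanish, so $M$ is diagonal. The diagonal part of the equation then gives $M_x=0$.
Thus $M={\bf 1}$ and $Q=\hat Q$.

Properties P.4 and P.5, with \eqref{half}, prove the first sentence of the theorem.

\paragraph*{Property P.6 :}
Suppose that $q_j\to q$ weakly. By the Arzel\`a-Ascoli theorem and the integral form
of \eqref{zs}, $Y_j\to Y$ locally uniformly in $x$. Let $\eta>\sup\|q_j\|^2$. Any
limit point $v$ of $F_j(k,0)$ has second component of modulus at least $1/2$, and
$|e^{-ikx}Yv|\le1$. By Lemma \ref{l:jost}, $v$ is parallel to $F(k,0)$. So
$\rho_j(k)\to\rho(k)$, and with P.4 this proves the direct implication.

Conversely, if the spectral conditions hold, the $q_j$ are bounded in $L^2$. The
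transform of any weak limit point agrees with $\rho$ on a ray, hence everywhere. So
$q_j\to q$ weakly by P.5, and the norms converge by P.4.

\paragraph*{Property P.7 :}
A function of the form \eqref{fact} satisfies, by dominated convergence,
\begin{equation}\label{aas}
2\eta\,(1-\alpha(i\eta))\to4\sum\im k_n+\mu(\R)\quad(\eta\to\infty)\ .
\end{equation}
Take a pair as in P.7. Then $|\alpha|^2+|\beta|^2\le1$ in $\C_+$, so
$\rho(i\eta)\to0$. Lemma \ref{l:green} gives $u_\rho\le-\log|\alpha|^2$ and hence
$E(\rho)<\infty$. By the same lemma $(\beta,\alpha)^T=\chi F_\rho$ with $|\chi|\le1$.
Since $|\chi|=1$ a.e. on $\R$, the function $\chi$ is inner, and
$\chi(i\eta)\to1$. The components of $F_\rho$ have no common inner factor, because
dividing by one would contradict Lemma \ref{l:green}. So the pair equals $F_\rho$
exactly when it has no common inner factor.

Now let $\rho\in\cR$ and $(\beta,\alpha)^T=F_\rho$. Canonical factorization gives
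$$-\log|\alpha(k)|^2=2\sum_n\Gamma(k,k_n)
+\int\frac{\eta\,d\mu(\lambda)}{|\lambda-k|^2}+\delta\eta\ ,\quad\mu\ge0\ ,\
\delta\ge0\ .$$
By \eqref{lift} and Fatou's lemma at $k\to i\infty$, we have $\delta=0$, and
$\sum\im k_n$ and $\mu(\R)$ are finite. So \eqref{fact} holds, the constant factor
being fixed by $\alpha(i\eta)\to1$. The density of $\mu$ is
$-\pi^{-1}\log|\alpha|^2=\pi^{-1}\log(1+|\rho|^2)$. Comparison of \eqref{aas} with
\eqref{mass} gives \eqref{trace}.\eop

The three terms of \eqref{trace} can be prescribed independently. Take any sequence
$k_n\in\C_+$ with $\sum\im k_n<\infty$, repetitions allowed, and any finite singular
measure $\mu_s\ge0$. Take any $f>0$ such that $\log(1+f^2)$ and
$(1+\lambda^2)^{-1}\log f$ are integrable. Define $\alpha$ by \eqref{fact} with
$d\mu=\pi^{-1}\log(1+f^2)d\lambda+d\mu_s$, and let $\beta$ be the outer function of
modulus $f/\sqrt{1+f^2}$. By P.7 this is the Jost vector of an $L^2$ potential with
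poles $k_n$, singular measure $\mu_s$, and $|\rho|=f$ on $\R$.

\subsection{Reduction}

By \eqref{ab}, the Jost vector of $\bar q$ is $\overline{F(-\bar k,x)}$. Hence, by
P.5, the potential is real if and only if $\overline{\rho(-\bar k)}=\rho(k)$. This is
the case of sine-Gordon.

\section{The Dirichlet problem for SRS\label{sec:srs}}

\subsection{Boundary values and Lax pair}

The pump $a(\lambda,x,t)$, the Stokes wave $b(\lambda,x,t)$ and the medium $q(x,t)$
obey, for $x,t>0$ and $\lambda\in\R$,
\begin{equation}\label{srs}
a_x=qbe^{2i\lambda x}\ ,\quad b_x=-\bar qae^{-2i\lambda x}\ ,\quad
q_t=-\int a\bar be^{-2i\lambda x}dg(\lambda)\ ,
\end{equation}
\begin{equation}\label{data}
a(\lambda,0,t)=A(t)\ ,\quad b(\lambda,0,t)=B(t)\ ,\quad q(x,0)=c(x)\ .
\end{equation}
We assume that $g\ne0$ is a finite positive Borel measure, that
$A,B\in L^2_{\rm loc}[0,\infty)$, and that $c\in L^2(0,\infty)$. We put
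$$n=|A|^2+|B|^2\ ,\quad N(t)=\int_0^tn\,ds\ ,\quad
\cI(k)=\int\frac{dg(\lambda)}{\lambda-k}\ .$$
The first two equations of \eqref{srs} say that
$$w=(ae^{-i\lambda x},be^{i\lambda x})^T=Y(\lambda,x,t)(A,B)^T\ ,$$
and so $|a|^2+|b|^2=n$. By a solution we mean a function $q$, continuous in $t$ with
values in $L^2(0,L)$ for every $L$, which satisfies the third equation in integrated
form.

For real $\lambda$, unitarity and Duhamel's formula give
$|Y-\hat Y|\le\int_0^x|q-\hat q|$. The map $q\mapsto\int w_1\bar w_2\,dg$ is
therefore Lipschitz on $L^2(0,L)$, with constant $2Lg(\R)n(t)$. Picard iteration gives
a unique global solution. From $\partial_t|q|^2+\partial_x\int|a|^2dg=0$ we obtain
\begin{equation}\label{cons}
\int_0^L|q(x,t)|^2dx=\int_0^L|c|^2dx
+\int_0^t\!\!\int\big(|A(s)|^2-|a(\lambda,L,s)|^2\big)\,dg\,ds\ .
\end{equation}
The inner integral is bounded by $g(\R)n(s)$ in modulus. Hence $\|q(\cdot,t)\|$ is
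finite and continuous in $t$, and $q\in C([0,\infty);L^2(0,\infty))$.

Let $w^\perp=J\bar w=(-\bar w_2,\bar w_1)^T$, which solves the same equation in $x$ as
$w$. For $k\in\C_+$ we take the Lax matrix of \cite{ls} with a scalar added:
\begin{equation}\label{V}
V(k,x,t)=\frac i2\int\frac{w^\perp(w^\perp)^\dagger}{\lambda-k}\,dg(\lambda)\ .
\end{equation}
With this choice $V+V^\dagger\le0$ and $|V|\le g(\R)n/2\eta$. Equations \eqref{srs} give
$$V_x-[-ik\sigma_3+Q,V]=\frac12\int[\sigma_3,w^\perp(w^\perp)^\dagger]\,dg=Q_t\ ,$$
that is $(Y^{-1}VY)_x=Y^{-1}Q_tY$. Since $q$ is absolutely continuous in $t$ with values
in $L^2(0,L)$, the matrix $Y$ is absolutely continuous in $t$, and
$Y_t=Y\int_0^xY^{-1}Q_tY$. Therefore
\begin{equation}\label{Yt}
Y_t=VY-YV|_{x=0}\ ,\qquad V|_{x=0}=\frac i2\,\cI(k)\,n(t)\,\Pi(t)\ ,
\end{equation}
where $\Pi(t)$ is the orthogonal projector on $(-\bar B,\bar A)^T$.

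\subsection{Evolution of the spectral transform}

Let $W(k,t)$ be the solution of the linear equation
\begin{equation}\label{W}
W_t=\frac i2\,\cI(k)\,n(t)\,\Pi(t)\,W\ ,\qquad W(k,0)={\bf 1}\ .
\end{equation}
Let $F(k,x,t)$ be the Jost vector of $q(\cdot,t)$, and put $F_c(k)=F(k,0,0)$. Both $W$
and $F_c$ are determined by the data \eqref{data}.

\begin{theorem}\label{t:flow}
For all $t\ge0$ and $k\in\C_+$, the spectral transform $\rho(k,t)$ of the solution is the
ratio of the components of $W(k,t)F_c(k)$. Equivalently, it is the solution on the Riemann
sphere of
\begin{equation}\label{ric}
\rho_t=\frac i2\,\cI\,\big[\bar AB\rho^2-(|A|^2-|B|^2)\rho-A\bar B\big]\ .
\end{equation}
In particular this Riccati flow maps $\cR$ into itself.
\end{theorem}
\pf The vector $G=e^{-ikx}YWF_c$ solves \eqref{ab}. By \eqref{Yt} it also solves
$G_t=VG$, and $G=F$ at $t=0$. Since $V+V^\dagger\le0$, we have $|G|\le1$ for all $x$ and
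$t$. Lemma \ref{l:jost} gives
\begin{equation}\label{G}
G(k,x,t)=\chi(k,t)F(k,x,t)\ ,\qquad0<|\chi|\le1\ .
\end{equation}
At $x=0$ this is the first assertion, and \eqref{ric} is \eqref{W} written for the ratio.
By Theorem \ref{t:main} every element of $\cR$ is the transform of some $c$, and the
transform of $q(\cdot,t)$ is in $\cR$.\eop

Equation \eqref{ric} is the one found in \cite{ls}. For evolution formulae of this type in
a half-plane $\eta>M$, see \cite{sakh}.

\subsection{The output fields}

Write $g=g_{ac}+g_s$ for the Lebesgue decomposition. On the singular part we need a
condition on the input.

\medskip\noindent
{\bf (H)} $n>0$ a.e., and $\Pi$ has a right-continuous version of locally bounded variation
on $[0,\infty)$ whose jumps all have norm less than 1.
\medskip

\noindent The last requirement means that the direction of $(A,B)$ never jumps to the
orthogonal one. The solution up to time $T$ depends only on the input up to time $T$, so
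pulses of finite duration are included.

\begin{theorem}\label{t:out}
(i) For every $t$, as $x\to\infty$,
\begin{equation}\label{acout}
a\to\frac{A-\rho B}{\tau}\ ,\quad b\to\frac{\bar\rho A+B}{\bar\tau}
\qquad\hbox{in}\ L^2(dg_{ac})\ .
\end{equation}
(ii) Assume {\rm (H)}. For $g_s$-almost every $\lambda$ there is a time
$t_*(\lambda)\in[0,\infty]$ such that, for all $t\ge0$,
\begin{equation}\label{tstar}
N(\min(t,t_*(\lambda)))=\liminf_{\eta\to0}
\frac{-\log|W(k,t)F_c(k)|^2}{\im\cI(k)}\ ,\quad k=\lambda+i\eta\ .
\end{equation}
The outgoing light is all pump before $t_*$ and all Stokes after $t_*$: for every
$T<\infty$,
\begin{equation}\label{sout}
\lim_{x\to\infty}\int_0^T\!\!\int\Big|\,|a(\lambda,x,t)|^2-n(t)\,1_{t<t_*(\lambda)}\Big|\,
dg_s\,dt=0\ .
\end{equation}
Moreover $t_*(\lambda)=0$ for $g_s$-almost every $\lambda$ such that
\begin{equation}\label{crit}
\limsup_{\eta\to0}\ |\Pi(0)F_c(\lambda+i\eta)|\,/\,|F_c(\lambda+i\eta)|<1\ .
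\end{equation}
\end{theorem}
Formula \eqref{acout} is that of \cite{ls}, proved here without integrability of $q$. It
cannot be used on the singular part, where $\rho$ need not have boundary values.

\subsection{Why it works}

We prove Theorem \ref{t:out} in five steps. The first one gives (i).

\paragraph{Step 1:} {\em the absolutely continuous part.} Fix $t$. The potential
$q1_{[0,L]}$ has at $x=0$ the Jost vector
$F^L=(\beta^L,\alpha^L)^T=e^{ikL}Y(k,L)^{-1}e_2$. As $Y\in SU(2)$ for real $\lambda$,
\begin{equation}
a(\lambda,L)=A\alpha^L-B\beta^L\ ,\qquad
b(\lambda,L)=A\overline{\beta^L}+B\overline{\alpha^L}\ .
\end{equation}
In $\C_+$, \eqref{Ybound} gives $|F^L(k)-F(k,0)|\le|e_2-F(k,L)|\to0$. The functions are
uniformly bounded, so their boundary values converge weakly in
$L^2(d\lambda/(1+\lambda^2))$. They all have modulus 1, and by P.4 so has the limit. The
convergence is therefore strong, hence in Lebesgue measure on bounded sets, and hence, by
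boundedness, in $L^2(dg_{ac})$.

\paragraph{Step 2:} {\em the factor $\chi$ records the transmitted pump.} Let
$p(\lambda,t)\in[0,1]$ be any weak-$*$ limit of $|a|^2/n$ in $L^\infty(dg\,dt)$, along a
sequence $x\to\infty$. In the second component of
$$G(k,x,t)=F(k,x,0)+\int_0^tVG\,ds$$
we have $G\to\chi e_2$ boundedly, by \eqref{G}. Also
$V_{22}=\frac i2\int|a|^2dg/(\lambda-k)$. In the limit,
$$\chi(k,t)=1+\frac i2\int_0^t\chi(k,s)\,n(s)\int\frac{p(\lambda,s)}{\lambda-k}\,dg\,ds\ .$$
Solving this equation we get
\begin{equation}\label{chi}
-\log|\chi(k,t)|^2=\int\frac{\eta\,f_t(\lambda)}{|\lambda-k|^2}\,dg\ ,\qquad
f_t(\lambda)=\int_0^tn(s)\,p(\lambda,s)\,ds\ .
\end{equation}
Note that $\im\cI=\int\eta\,|\lambda-k|^{-2}dg$. We use two standard facts on vertical
limits of Poisson integrals \cite{jak}. For bounded $f$, the ratio of the Poisson integrals
of $f\,dg$ and $dg$ tends to $f(\lambda)$ at $g$-almost every $\lambda$. The Poisson integral
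of $dg$ tends to infinity at $g_s$-almost every $\lambda$. So for $g_s$-almost every
$\lambda$ and all rational $t$, as $\eta\to0$,
\begin{equation}\label{fatou}
\im\cI(\lambda+i\eta)\to\infty\ ,\qquad
\frac{-\log|\chi(\lambda+i\eta,t)|^2}{\im\cI(\lambda+i\eta)}\to f_t(\lambda)\ .
\end{equation}

\paragraph{Step 3:} {\em the Jost vector does not contribute.} By P.4,
$u_t=-\log|F(\cdot,0,t)|^2$ is a pure Green potential. We claim that there is a sequence
$\eta_j\to0$ such that, for $g$-almost every $\lambda$ and all rational $t$,
\begin{equation}\label{small}
u_t(\lambda+i\eta_j)\,/\,\im\cI(\lambda+i\eta_j)\to0\ .
\end{equation}
Add the $u_t$, for rational $t\ge0$, with sufficiently small positive weights. It is then
enough to treat one potential $u=\int\Gamma(\cdot,z)\,d\omega(z)$ with
$\int y\,d\omega<\infty$.

Let $d\nu_\eta=dg(\lambda)/\im\cI(\lambda+i\eta)$. If $K$ is an interval of length $\eta$ and
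$\lambda\in K$, then $\im\cI(\lambda+i\eta)\ge g(K)/2\eta$. So $\nu_\eta(K)\le2\eta$. Cut $\R$
into such intervals, starting from $\re z$. The monotonicity of $\Gamma$ and \eqref{green} give
$$\int\Gamma(\lambda+i\eta,z)\,d\nu_\eta\le
4\eta\log\left|\frac{\eta+y}{\eta-y}\right|+4\pi\min(\eta,y)\ .$$
Consequently
$$\int_\delta^{2\delta}\frac{d\eta}\eta\int u(\lambda+i\eta)\,d\nu_\eta\le
\int\big[4\Lambda(\delta,y)+4\pi\min(2\delta,y)\big]\,d\omega\ .$$
By \eqref{Lambda} and dominated convergence this tends to 0 with $\delta$. So
$\int u(\lambda+i\eta)\,d\nu_\eta\to0$ along some sequence $\eta\to0$, and a subsequence
satisfies \eqref{small}.

\paragraph{Step 4:} {\em a single switch.} Let $U=WF_c$ and $m(k,t)=|\Pi U|^2/|U|^2$. We claim
that, if $\im\cI(k_j)\to\infty$, then a subsequence of $m(k_j,\cdot)$ converges a.e. to
$1_{t<t_*}$ for some $t_*\in[0,\infty]$.

We have $m={\rm tr}(\Pi Z)$, where $Z=UU^\dagger/|U|^2$ is an absolutely continuous projector of
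rank one. Equation \eqref{W} gives
\begin{equation}\label{m}
\partial_t\log|U|^2=-n\,m\,\im\cI\ ,\qquad{\rm tr}(\Pi Z_t)=-n\,m(1-m)\,\im\cI\ .
\end{equation}
Let $v(t)$ be the variation of $\Pi$ on $[0,t]$ in operator norm. Since
$|{\rm tr}(Z\,d\Pi)|\le dv$, we get for $s<t$
\begin{equation}\label{bv}
m(t)-m(s)+\im\cI\int_s^tn\,m(1-m)\le v(t)-v(s)\ .
\end{equation}
Thus $m-v$ is nonincreasing, and by Helly's theorem a subsequence of $m(k_j,\cdot)$ converges
everywhere to some $m_\infty$. By \eqref{bv}, $m_\infty$ takes only the values 0 and 1 on a set
$\cal T$ of full measure, and
$$m_\infty(t)-m_\infty(s)\le v(t)-v(s)\ .$$
By (H), each point has a neighborhood on which the oscillation of $v$ is less than 1. There
$m_\infty|_{\cal T}$ cannot increase. As $\cal T$ is dense, $m_\infty|_{\cal T}$ is nonincreasing,
which proves the claim. If $m_\infty(0)<1$, the right-continuity of $v$ gives $m_\infty<1$ near
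$t=0$, and so $t_*=0$.

\paragraph{Step 5:} {\em conclusion.} Denote by $X(k,t)$ the quotient in \eqref{tstar}. By
\eqref{G} at $x=0$ and by \eqref{m}, it has the two expressions
\begin{equation}\label{X}
X=\frac{-\log|\chi|^2+u_t}{\im\cI}=\frac{u_0}{\im\cI}+\int_0^tn\,m\,ds\ .
\end{equation}
Fix $\lambda$ for which \eqref{fatou} and \eqref{small} hold, and let $t$ be rational. Since
$u_t\ge0$, the first expression shows that $\liminf X=f_t(\lambda)$, and that this value is
attained along $k_j=\lambda+i\eta_j$. The second expression and Step 4 then give
\begin{equation}
f_t(\lambda)=N(\min(t,t_*(\lambda)))\ .
\end{equation}
These equalities extend to all $t$, because $|X(k,t)-X(k,s)|\le|N(t)-N(s)|$. This proves
\eqref{tstar}, and the last remark of Step 4 proves the criterion \eqref{crit}.

As $N$ is strictly increasing, \eqref{tstar} defines $t_*$ as a measurable function which does not
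depend on the limit $p$ chosen in Step 2. Hence every such limit equals $1_{t<t_*(\lambda)}$ almost
everywhere for $dg_s\,dt$. Since $p$ takes only the values 0 and 1, we have
$\big||a|^2-np\big|=(|a|^2-np)(1-2p)$. The weak convergence therefore implies \eqref{sout}.\eop

\subsection{The sharp line}

Let $g=\kappa\delta_0$ with $\kappa>0$, and assume (H). Then \eqref{cons} and \eqref{sout} give
\begin{equation}\label{bal}
\|q(\cdot,t)\|^2=\|c\|^2+\kappa\int_0^t|A|^2ds-\kappa N(\min(t,t_*))\ .
\end{equation}
In particular $\kappa\int_0^{t_*}|B|^2\le\|c\|^2$. For a medium initially at rest we have $q=0$ and
$a=A$ as long as $B$ vanishes. In that case $t_*$ is therefore exactly the time at which the Stokes
input begins.

The Maxwell-Bloch system of \cite{lm} is the case $\kappa=2$, $n=1$, with population inversion
$D=|a|^2-|b|^2$ and polarization $2a\bar b$. Our $x$ is then the retarded time, our $t$ is the depth
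in the medium, and $c$ is the incident pulse. The unstable medium is $(A,B)=(1,0)$.

\begin{corollary}
Let a pulse $c\in L^2(0,\infty)$, $c\ne0$, with $F_c=(\beta,\alpha)^T$, enter the unstable medium, and
put
\begin{equation}
s_\beta=\liminf_{\eta\to0}\ \eta\log\frac1{|\beta(i\eta)|}\ .
\end{equation}
Then $s_\beta<\infty$. As $x\to\infty$, $D$ converges in $L^1_{\rm loc}(dt)$ to $+1$ for $t<s_\beta$
and to $-1$ for $t>s_\beta$. Thus the whole medium decays if and only if $s_\beta=0$. Every value
$s_\beta\ge0$ occurs.
\end{corollary}
\pf Here $W={\rm diag}(1,e^{-it/k})$ and $\im\cI(i\eta)=2/\eta$. Define $s_\alpha$ like $s_\beta$.
Formula \eqref{tstar} reads $\min(t,t_*)=\min(s_\beta,t+s_\alpha)$, and $t\to\infty$ gives
$t_*=s_\beta$. By \eqref{G} and \eqref{chi},
$$|\beta(k)|\le|\chi(k,t)|=\exp\big(-\min(t,t_*)\,\eta/|k|^2\big)\ .$$
So $t_*=\infty$ would force $\beta=0$, and then $c=0$ by P.5.

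For $s\ge0$ take $\rho=ie^{-is/k}/(k+i)$, and let $\alpha$ be the outer function \eqref{fact} of modulus
$(1+|\rho|^2)^{-1/2}$. By P.7, $(\rho\alpha,\alpha)^T$ is the Jost vector of an $L^2$ pulse. Since
$1/2\le|\alpha|^2\le1$, it has $s_\beta=s$.\eop

A zero of $\beta$ of finite order at $k=0$ gives $s_\beta=0$. Such a pulse makes the whole medium decay,
whatever solitons or spectral singularities it contains.

\subsection{Summary of the method of solution of SRS}

On a time interval $[0,T]$ the solution is obtained as follows.

1 - Compute $F_c$ from the initial datum by \eqref{volt}.

2 - Solve the linear equation \eqref{W}. The ratio of the components of $WF_c$ is $\rho(k,t)$.

3 - Choose $4\gamma>\|c\|^2+g(\R)\int_0^T|A|^2dt$. By \eqref{cons} and P.4 this one value serves for all
$t\le T$. Solve \eqref{c1}\eqref{c2} and get $q$ from \eqref{q}. No pole has to be located.

4 - Read the output from \eqref{acout} and, under (H), from \eqref{tstar}.

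\section{The Dirichlet problem for sine-Gordon\label{sec:sg}}

\subsection{Boundary values and Lax pair}

We consider real solutions of
\begin{equation}\label{sg}
\theta_{xt}+\sin\theta=0\ ,\quad\theta(0,t)=\theta_0(t)\ ,\quad\theta(x,0)=\tilde\theta(x)\ ,
\end{equation}
where $\theta_0$ is measurable, $\tilde\theta(0)=\theta_0(0)$ and $\tilde\theta_x\in L^2(0,\infty)$. The
initial datum need not have a limit at infinity. The equation is understood as
$$\theta=\theta_0-2\int_0^xq\ ,\qquad q_t=\tfrac12\sin\theta\ .$$
This is \eqref{srs} with $g=\delta_0$, $c=-\tilde\theta_x/2$ and
\begin{equation}
a=-\sin(\theta/2)\ ,\qquad b=\cos(\theta/2)\ .
\end{equation}
Picard iteration keeps $q$ real, so \eqref{sg} has a unique solution. The projector $\Pi$ is the one on
$(\cos\frac12\theta_0,\sin\frac12\theta_0)^T$, and two values $\theta_0,\theta_0'$ give projectors at
distance $|\sin\frac12(\theta_0-\theta_0')|$.

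\subsection{Evolution of the spectral transform and output}

By Theorem \ref{t:flow} the transform of $q=-\theta_x/2$ obeys
\begin{equation}
\rho_t=\frac i{4k}\big[\rho^2\sin\theta_0-2\rho\cos\theta_0-\sin\theta_0\big]
\end{equation}
and stays in $\cR$. The method of section \ref{sec:srs} thus solves \eqref{sg} for every measurable
boundary datum. The behavior at infinity is as follows.

\begin{theorem}\label{t:sg}
Let $\theta_0$ be right-continuous and of locally bounded variation, with no jump equal to an odd multiple
of $\pi$. Let $t_*$ be given by \eqref{tstar} with $\lambda=0$, $N(t)=t$ and $\cI=-1/k$.

(i) As $x\to\infty$, $\cos\theta$ converges in $L^1_{\rm loc}(dt)$ to $-1$ for $t<t_*$ and to $+1$ for
$t>t_*$. Moreover
\begin{equation}\label{sgbal}
\|\theta_x(\cdot,t)\|^2=\|\tilde\theta_x\|^2+2\int_0^t(1-\cos\theta_0)\,ds-4\min(t,t_*)\ .
\end{equation}

(ii) If in addition $\tilde\theta_x\in L^1$ and $\cos\tilde\theta(\infty)\ne-1$, then $t_*=0$.

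(iii) For each such $\theta_0$ and each $t_1>0$ there is an initial datum with $\tilde\theta_x\in L^2$ and
$t_*=t_1$.
\end{theorem}
\pf Condition (H) holds, and (i) is \eqref{sout} together with \eqref{bal}.

For an integrable potential the Neumann series of \eqref{volt} converges uniformly in $\eta\ge0$, so $F_c$ is
continuous at $k=0$. There \eqref{ab} is a rotation, and
$$F_c(0)=(-\sin\tfrac12\vartheta,\cos\tfrac12\vartheta)^T\ ,\qquad
\vartheta=\theta_0(0)-\tilde\theta(\infty)\ .$$
The left-hand side of \eqref{crit} is then $|\sin\frac12\tilde\theta(\infty)|$, which proves (ii).

For (iii), note that $\theta(x,t_1-t)+\pi$ solves the sine-Gordon equation whenever $\theta$ does. So the
problem can be solved in both directions from $t=t_1$. Prescribe $\theta_x(\cdot,t_1)=\kappa1_{[0,1]}$, with
a real $\kappa$ such that
$$\cos(\theta_0(t_1)+\kappa)\ne-1\ ,\qquad\cos(\theta_0(t_1-0)+\kappa)\ne1\ .$$
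Statement (ii) applies to the forward and to the reversed problem. Hence $\cos\theta\to1$ for $t>t_1$ and
$\cos\theta\to-1$ for $t<t_1$. The value of this solution at $t=0$ is the required datum.\eop

\subsection{An explicit example}

Take a constant boundary value $\theta_0=\varphi\in(0,\pi)$ and $\tilde\theta_x=0$, which is the first stage of
the example of \cite{ls}. Then $W={\bf 1}+(\zeta-1)\Pi$ with $\zeta=e^{-it/2k}$, and
\begin{equation}
\rho(k,t)=\frac{(\zeta-1)\sin\varphi}{1+\cos\varphi+(1-\cos\varphi)\zeta}\ .
\end{equation}
For $t>0$ this function has no limit as $k\to0$ on the real axis. It nevertheless belongs to $\cR$. By Theorem
\ref{t:sg} we have $t_*=0$, so $WF_c$ is the Jost vector and $E(\rho)=t\sin^2(\varphi/2)$.

For $\varphi<\pi/2$ there are no poles. For $\varphi>\pi/2$ put $\ell=\log\tan^2(\varphi/2)$. The poles, found in
\cite{ls}, and their total contribution to \eqref{trace} are
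\begin{equation}
k_n=\frac{t/2}{(2n+1)\pi-i\ell}\ ,\quad n\in{\mathbb Z}\ ,\qquad
4\sum_n\im k_n=t\tanh\frac\ell2=-t\cos\varphi\ .
\end{equation}
The remaining energy is $t\cos^2(\varphi/2)$.

The value $\varphi=\pi/2$ is excluded in \cite{ls}, because $\rho=-i\tan(t/4k)$ has infinitely many real poles.
Theorem \ref{t:main} applies to it unchanged, and \eqref{c1}\eqref{c2} reconstruct the solution for any
$\gamma>t/8$. Here $\alpha=(1+\zeta)/2$ is outer, and \eqref{trace} becomes
\begin{equation}
\frac t2=\frac1\pi\int_\R\log\Big(1+\tan^2\frac t{4k}\Big)dk
=-\frac t{4\pi}\int_\R\frac{\log\cos^2s}{s^2}\,ds\ ,
\end{equation}
in agreement with the classical value $-2\pi$ of the last integral.

The same example shows that the condition on the jumps cannot be dropped. Let $\theta_0=\varphi$ for $t<1$ and
$\theta_0=\varphi+\pi$ for $t\ge1$. By time reversal and uniqueness, $\theta(x,t)=\theta(x,2-t)+\pi$ for $1<t<2$.
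Hence $\cos\theta$ tends to $+1$ on $(0,1)$ and to $-1$ on $(1,2)$, and the output switches in the opposite
direction.

\end{document}
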